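\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\overline{\mathcal{L}}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{On the Galois orbits of some Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a variation of Hodge structure of K3 type, with signature $(2,b)$ and full monodromy, on a projective curve over a number field. Its Hodge locus has about $X^{(b+2)/2}$ points of norm at most $X$. We prove that almost all of them have degree at least $X^{(b+2)/8-\epsilon}$. This exponent grows linearly with the rank and is within a factor $4$ of the largest one possible. No isogeny estimate is used. We show instead that the Galois orbits form a spherical code in the Arakelov class group of a congruence cover of the curve.
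\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth, projective, geometrically connected curve over a number field $K\subset\C$. Let $\V_\Z$ be a polarized integral variation of Hodge structure of weight $2$ on $S_\C$ with $h^{2,0}=1$, whose fibers are isomorphic to an even lattice $(V,Q)$ of signature $(2,b)$, $b\geq3$. We make two assumptions.
\begin{enumerate}
\item[(a)] The period map, which takes values in an orthogonal modular variety, is defined over $\overline\Q$.
\item[(b)] The Zariski closure of the monodromy group contains $\mathrm{SO}(V)$.
\end{enumerate}
The first one holds for every family of quasi-polarized K3 surfaces over $S$ \cite{MP15}.

For $n\geq1$, let $Z(n)$ be the divisor of points of $S$ carrying a Hodge class $\lambda$ of \emph{norm} $n$, that is, with $Q(\lambda)=-n$. Locally, it is the sum over all flat integral sections $\lambda$ of norm $n$ of the divisors of the functions $(\lambda.\omega)$, where $\omega$ generates the Hodge line bundle. Its points are always counted with multiplicity. Let $A$ be the set of positive integers represented by $-Q$. Tayou \cite{Tay20} proved that
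\begin{equation}\label{count}
\deg Z(n)\asymp n^{b/2}\quad(n\in A,\ n\to\infty),\qquad \sum_{n\leq X}\deg Z(n)\asymp X^{(b+2)/2},
\end{equation}
and that $Z(n)$ equidistributes in $S(\C)$. Tayou and Tholozan \cite{TT23} extended the equidistribution to Hodge loci of arbitrary codimension.

The divisors $Z(n)$ are defined over a fixed number field, so one can ask how they break into Galois orbits. For $b=1$ they consist of CM points. The orbits are then described by class field theory, and have size at least $n^{1/2-\epsilon}$ for primitive classes by Siegel's theorem. For larger $b$ no reciprocity law is available. One expects that most points of $Z(n)$ have degree close to the upper bound $n^{b/2}$. Our main result gives the fourth root of this bound, and slightly more on average over $n$.

\begin{theorem}\label{main}
Let $\V_\Z$ be as above and let $\epsilon>0$.
\begin{itemize}
\item[(i)] As $X\to\infty$, all but $o(X^{(b+2)/2})$ points $s$ of $\sum_{n\leq X}Z(n)$ satisfy
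$$[K(s):K]\geq X^{\frac{b+2}{8}-\epsilon}.$$
\item[(ii)] Let $\eta>0$ and let $p$ be a prime, large enough in terms of $\V_\Z$ and $\eta$. For every sufficiently large $n\in A$ prime to $p$, all but $\eta\deg Z(n)$ points $s$ of $Z(n)$ satisfy
$$[K(s):K]\geq n^{\frac b8-\epsilon}.$$
\end{itemize}
\end{theorem}

Here are two consequences for K3 surfaces. By \emph{almost all} we mean all but a proportion tending to $0$.

\begin{corollary}\label{quartic}
Consider a Lefschetz pencil of quartic surfaces in $\mathbb P^3$ over a number field. The number of its members carrying a nonzero divisor class $\lambda$ of degree $0$ with $(\lambda.\lambda)\geq-2X$ has order $X^{21/2}$. For almost all of them, the parameter is an algebraic number of degree at least $X^{21/8-\epsilon}$.
\end{corollary}

\begin{corollary}\label{elliptic}
Let $\mathcal X\to S$ be a family of K3 surfaces with a quasi-polarization $H$, and assume \textup{(b)} for $H^\perp$. The number of fibers carrying a line bundle of square zero of the form $jH+\lambda$, with $\lambda\perp H$, has order $j^{19}$. These fibers are elliptic. As $j\to\infty$ through the primes, almost all of them lie over points of degree at least $j^{19/4-\epsilon}$.
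\end{corollary}

By Cadoret and Tamagawa \cite{CT13}, the Hodge locus has only finitely many points of each degree; see also Ellenberg, Hall and Kowalski \cite{EHK12}. These results apply Faltings' theorem to congruence covers of $S$ and give no rate. Power lower bounds come from the estimates of Masser and W\"ustholz \cite{MW94} for the Kuga--Satake variety, combined with a bound for the height. The exponents obtained in this way are small and are not known to increase with $b$. For isogenous pairs of elliptic curves, the estimate of Gaudron and R\'emond \cite{GR14} gives the exponent $1/2$ at points of small height.

Lower bounds for Galois orbits have mostly been studied for the Zilber--Pink conjecture \cite{HP12,Pap26,ADEF26}, of which a proof was recently announced \cite{OAI26}. There one needs some positive exponent at every atypical point. Theorem \ref{main} is about the size of the exponent at typical points, and does not use that conjecture.

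We do not reach the expected exponent $b/2$, and we do not prove that individual Galois orbits equidistribute. We also leave aside curves which meet the boundary of the modular variety.

\subsection{Outline of the proof}
Fix a large prime $p$. Let $S_k\to S$ be a component of the cover parametrizing non-isotropic lines in $\V_\Z/p^k$, and let $r$ be its degree. A closed point of the Hodge locus, of degree $d$, lifts to a closed point of the same degree on such a cover. The lift defines a vector in the Arakelov class group of a model of $S_k$. We prove three facts, stated here up to logarithms.
\begin{enumerate}
\item The vectors lie in a Euclidean space of dimension $O(r)$. This comes from the arithmetic Hodge index theorem and a $p$-descent.
\item Two distinct vectors have inner product at most $O(d^2/r)$. This comes from the positivity of local intersection numbers, a spectral gap, and a bound for the average height.
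\item Most vectors have squared length $\gg d$. By Serre--Tate theory, the cover is of the form $w\mapsto w^{p^k}$ near an ordinary Hodge point. Hence the lift meets the other sheets modulo $p$, and its self-intersection drops at each step of the tower.
\end{enumerate}
For $r$ slightly larger than $d^2$, a bound for spherical codes leaves room for only $r^{3/2}\approx d^3$ such vectors. They account for $d^4$ geometric points, and we compare this with \eqref{count}.

Counting points through their angles in the Mordell--Weil lattice goes back to Mumford \cite{Mum65}. Helfgott and Venkatesh \cite{HV06} combined it with local heights and spherical codes. Rank bounds in pro-$p$ towers are familiar from Iwasawa theory; see \cite{Ell06}. Our treatment of the supersingular points follows the lattice counts of Maulik, Shankar and Tang \cite{MST22}.

\subsection{Outline of the paper}
Section 2 proves a counting theorem for closed points that lift along a tower of curves. It does not involve Hodge theory. Section 3 studies the Hodge locus at a large prime and shows that most of it satisfies the hypotheses of that theorem. Section 4 concludes the proof and deduces the corollaries.

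\subsection{Notations}
We write $f\ll g$ or $f=O(g)$ if $|f|\leq Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$. The degree of a point $s$ is $\deg s=[K(s):K]$. Once a prime $p$ is chosen, we fix an embedding $\overline K\subset\C_p$, with $|p|=1/p$.

\section{Closed points in a tower of curves}

\subsection{General setting}\label{setting}
Let $\cS$ be a regular projective model of $S$ over $\mathcal O_K$. Let $\cL$ be an ample line bundle on $\cS$ with a smooth hermitian metric of positive curvature. For a closed point $s\in S$ with closure $\bar s$, set
$$h(s)=\widehat{\deg}(\cL|_{\bar s})/\deg s.$$
After scaling the metric, we may assume that $h\geq1$ and $\cL^2>0$. For every embedding $\sigma:K\to\C$, the curvature defines a conformal metric on $S^\sigma(\C)$, and hence on its unramified covers.

Let $S=S_0\leftarrow S_1\leftarrow S_2\leftarrow\cdots$ be finite \'etale covers, geometrically connected over $K$. Let $r_k$ be the degree of $S_k\to S$ and $\cS_k$ the normalization of $\cS$ in $S_k$. We assume that there is a constant $c$ such that:
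\begin{enumerate}
\item[(T1)] $2\leq r_k/r_{k-1}\leq c$;
\item[(T2)] $\cS_k\to\cS$ is \'etale outside a finite set of primes independent of $k$;
\item[(T3)] the rank of $\Pic(S_k)$ is at most $cr_k$;
\item[(T4)] for every $\sigma$, the first nonzero eigenvalue of the Laplacian of $S_k^\sigma(\C)$ is at least $1/c$.
\end{enumerate}
Fix a prime $p$ above which $\cS$ is smooth.

\begin{definition}\label{wild}
A point $x\in S_k(\C_p)$ is \emph{wild} if the following holds. Let $\Delta$ be the residue disc of its image in $S$, and $\Omega$ the connected component through $x$ of the preimage of $\Delta$. There is an isomorphism $\Omega\simeq\{|w-1|<1\}$ under which $x$ corresponds to $1$, and under which all the $p$-th roots of unity have the same image in $S_{k-1}$.
\end{definition}

For $d,h\geq1$, let $\mathcal E(d,h)$ be the set of closed points $s\in S$ such that:
\begin{itemize}
\item $\deg s\leq d$ and $h(s)\leq h$;
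\item $s$ has a compatible system of lifts $x_k\in S_k(K(s))$;
\item for every $k\geq2$, at least half of the $K$-embeddings $K(s)\to\C_p$ send $x_k$ to a wild point.
\end{itemize}

\begin{theorem}\label{tower}
We have $|\mathcal E(d,h)|\ll d^3h^6(\log 2dh)^3$, with a constant independent of $d$ and $h$.
\end{theorem}

\subsection{Spherical codes}
The next lemma is a case of the linear programming bound of Delsarte, Goethals and Seidel \cite{DGS77}.

\begin{lemma}\label{code}
Let $u_1,\dots,u_M$ be unit vectors in a Euclidean space of dimension at most $R$. If $\langle u_i,u_j\rangle\leq\frac1{2\sqrt R}$ for all $i\neq j$, then $M\leq4R^{3/2}$.
\end{lemma}

\begin{proof}
Put $t_{ij}=\langle u_i,u_j\rangle$, $\beta=R^{-1/2}$ and
$$f(t)=(t-\tfrac\beta2)(t+\beta)^2=t^3+\tfrac32\beta t^2-\tfrac12\beta^3.$$
Since $f(t_{ij})\leq0$ for $i\neq j$, we have $\sum f(t_{ij})\leq Mf(1)\leq4M$. On the other hand, $\sum t_{ij}^3=\|\sum u_i^{\otimes3}\|^2\geq0$. The Gram matrix has trace $M$ and rank at most $R$, so $\sum t_{ij}^2\geq M^2/R$. Hence $\sum f(t_{ij})\geq\beta^3M^2$.
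\end{proof}

\subsection{The Arakelov class group}
Let $\mu_k$ be the area measure of $S_k^\sigma(\C)$, normalized to have mass $1$. Let $g_k(x,y)$ be the associated Green function. It has a singularity $-\log|x-y|$ on the diagonal, curvature $\mu_k$, and mean zero with respect to $\mu_k$.

\begin{lemma}\label{green}
There is a constant $C$ such that $g_k\geq-C(\log r_k)/r_k$ for all $k\geq1$.
\end{lemma}

\begin{proof}
Scale the metric so that $S^\sigma(\C)$ has area $1$, and let $P_t$ be the heat kernel of $S_k^\sigma(\C)$. Then
$$g_k(x,y)=2\pi\int_0^\infty\Big(P_t(x,y)-\frac1{r_k}\Big)\,dt.$$
The sum of $P_1(x,\cdot)$ over a fiber is a value of the heat kernel of the base, so $P_1(x,x)\ll1$. The spectral expansion and (T4) give $|P_t(x,y)-1/r_k|\ll e^{-(t-1)/c}$ for $t\geq1$. Use this for $t\geq1+c\log r_k$, and use $P_t\geq0$ for smaller $t$.
\end{proof}

The normal arithmetic surface $\cS_k$ is $\Q$-factorial \cite{MB89}. Let $W_k$ be the real vector space of Arakelov divisors on $\cS_k$ whose curvature is a multiple of $\mu_k$ at each embedding, modulo numerical equivalence. We still write $\cL\in W_k$ for the pullback of $\cL$. Its square is $r_k\cL^2>0$.

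By the theorem of Faltings and Hriljac \cite{Fal84,Hri85}, applied on a desingularization, the classes of generic degree zero have non-positive square. The intersection form therefore has exactly one positive direction. It follows that
$$\langle v,v'\rangle=-v\cdot v'$$
is positive definite on the orthogonal complement $\cL^\perp\subset W_k$.

The dimension of $W_k$ is at most the sum of the rank of $\Pic(S_k)$, the number of components of the reducible fibers of $\cS_k$, and $[K:\Q]$. By (T2), the fibers outside a fixed finite set of primes are smooth and connected. The other fibers have $O(r_k)$ components, since $\cS_k\to\cS$ is finite of degree $r_k$. With (T3), we obtain a constant $c'$ such that
\begin{equation}\label{dim}
\dim W_k\leq c'r_k.
\end{equation}

Let $x$ be a closed point of $S_k$ with image $s$, and assume $K(x)=K(s)$. We denote by $D_x\in W_k$ its closure, equipped with the Green function $\sum g_k(x',\cdot)$, where $x'$ runs over the complex points above $x$. Since $g_k$ has mean zero, $D_x\cdot\cL=h(s)\deg s$. Let $v_x$ be the orthogonal projection of $D_x$ to $\cL^\perp$. If $y$ is another such point, with image $s'$, then
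\begin{equation}\label{projection}
\langle v_x,v_y\rangle=-D_x\cdot D_y+\frac{h(s)h(s')\deg s\deg s'}{r_k\cL^2}.
\end{equation}

\begin{proposition}\label{angles}
Let $s\neq s'$ be points of $\mathcal E(d,h)$, with lifts $x$ and $y$ to $S_k$, $k\geq2$. Put $\theta=h^2(\log r_k)/r_k$. There is a constant $C$, independent of $k$, $d$ and $h$, such that
$$\langle v_x,v_y\rangle\leq C\theta\deg s\deg s',\qquad
\langle v_x,v_x\rangle\geq\frac{\log p}2\deg s-C\theta(\deg s)^2.$$
\end{proposition}

\begin{proof}
The finite part of $D_x\cdot D_y$ is non-negative, and Lemma \ref{green} bounds the archimedean part from below. With \eqref{projection}, this proves the first inequality.

Let $\pi:\cS_k\to\cS_{k-1}$ be the projection and $z=\pi(x)$. The function $\pi^*g_{k-1}(z',\cdot)$ is the sum of the $g_k(x',\cdot)$ over the preimages $x'$ of $z'$, because both have the same singularities, curvature and mean. Hence
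$$\pi^*D_z=D_x+D',$$
where $D'$ is a reduced horizontal divisor of degree at most $c\deg s$ which does not contain $x$, with its Green function defined as above. As $K(x)=K(z)$, the projection formula gives $D_x\cdot\pi^*D_z=D_z^2$. Therefore
$$\langle v_x,v_x\rangle\geq-D_x^2=D_x\cdot D'-D_z^2.$$
Formula \eqref{projection} at level $k-1$ and the inequality $\langle v_z,v_z\rangle\geq0$ give $D_z^2\leq C\theta(\deg s)^2$. The archimedean part of $D_x\cdot D'$ is at least $-C\theta(\deg s)^2$, by Lemma \ref{green}.

It remains to bound the finite part from below. Choose $a\geq1$ such that $aD'$ is Cartier. The finite part is the sum, over all primes $\ell$ and all embeddings $\iota:K(x)\to\C_\ell$, of the non-negative numbers $-\frac1a\log|\varphi(\iota x)|$. Here $\varphi$ is an equation of $aD'$ at the point of $\cS_k$ to which $\iota x$ reduces.

Suppose that $\ell=p$ and that $\iota x$ is wild. The disc $\Omega$ of Definition \ref{wild} is connected and $\cS_k\to\cS$ is finite, so all of $\Omega$ reduces to a single point. Thus $\varphi$ is an analytic function on $\Omega$, bounded by $1$. It vanishes to order $a$ at each $p$-th root of unity $\zeta\neq1$. By the Schwarz lemma,
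$$|\varphi(\iota x)|\leq\prod_{\zeta\neq1}|1-\zeta|^a=p^{-a}.$$
Each wild embedding therefore contributes at least $\log p$, and there are at least $\frac12\deg s$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
Let $B$ be a large constant, and take the least $k\geq2$ with $r_k\geq Bd^2h^4(\log2dh)^2$. By (T1), $r_k$ has this order of magnitude. The quantity $\theta d\sqrt{r_k}$ tends to $0$ as $B\to\infty$, uniformly in $d$ and $h$. For $B$ large, Proposition \ref{angles} gives $\langle v_x,v_x\rangle\geq\frac14\log p\cdot\deg s$, and then
$$\frac{\langle v_x,v_y\rangle}{\|v_x\|\,\|v_y\|}\leq\frac{4C\theta d}{\log p}\leq\frac1{2\sqrt{c'r_k}}.$$
By \eqref{dim} and Lemma \ref{code}, $|\mathcal E(d,h)|\leq4(c'r_k)^{3/2}$.
\end{proof}

\section{The Hodge locus at a large prime}

\subsection{The Kuga--Satake family}\label{KS}
Until Section \ref{end}, we assume that the lattice $V$ is maximal and that $\V_\Z$ is pulled back along a $K$-morphism $S\to\mathcal M_K$. Here $\mathcal M$ is the integral model of the GSpin Shimura variety of $(V,-Q)$. We recall what we need from \cite{MP16} and \cite[\S4]{AGHM18}.

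There is an abelian scheme $\mathcal A$ over $\mathcal M$. It comes with $\ell$-adic local systems $\V_\ell$ and a vector bundle with connection $(\cV,\nabla)$. They consist of endomorphisms of the corresponding realizations of $\mathcal A$, and act as $(V,-Q)$ acts on its Clifford algebra. The Hodge filtration of $\mathcal A$ is the kernel of an isotropic line $\omega\subset\cV$. We use the same letter for a local generator of this line.

An endomorphism $e$ of a fiber of $\mathcal A$ is \emph{special} if its realizations lie in these sheaves. Then $e\circ e$ is a non-negative integer, the \emph{norm} of $e$. The special endomorphisms of norm $n$ define a divisor $\mathcal Z(n)$ on $\mathcal M$. Its pullback to $S$ is $Z(n)$, since over $\C$ the special endomorphisms are the Hodge classes.

Choose $\cS$ and $\cL$ as in Section \ref{setting}. For a suitable integer $N$, the curve $\cS[1/N]$ is smooth and maps to $\mathcal M$. From now on $p$ is a large prime. In particular, it does not divide $2N$ or the discriminants of $V$ and $K$. Let $\cS_p$ be the fiber of $\cS$ over the residue field $\overline\F_p$ of $\C_p$.

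For $P\in\cS_p(\overline\F_p)$, the special endomorphisms of $\mathcal A_P$ form a positive definite lattice $L_P$ of rank at most $b+2$. If the rank is $b+2$, then $P$ is supersingular and $L_P\otimes\Z_\ell\simeq(V,-Q)\otimes\Z_\ell$ for all $\ell\neq p$.

On $\cS_p$, the conjugate filtration of $\mathcal A$ is the kernel of a second isotropic line $\cN\subset\cV$. This line is locally generated by horizontal sections, and $\cN\simeq\omega^{-p}$; see \cite{Ogu01} and \cite[\S4]{MP16}. The Clifford relation has two consequences.
\begin{itemize}
\item A point $P$ is ordinary if and only if $\omega_P$ and $\cN_P$ are not orthogonal.
\item The de Rham realization of any $e\in L_P$ is orthogonal to $\omega_P$ and to $\cN_P$, because $e$ preserves both filtrations.
\end{itemize}
We call $P$ \emph{superspecial} if $\omega_P=\cN_P$.

\subsection{Two towers}
By (b) and strong approximation \cite{MVW84}, the geometric monodromy of $\V_p$ contains the image of $\mathrm{Spin}(V)(\Z_p)$ when $p$ is large. This group acts transitively on the vectors whose norm is a given unit. For $k\geq1$, let $S_k^+$ and $S_k^-$ be the covers of $S$ parametrizing the lines of $\V_p/p^k$ generated by a vector whose norm is a square unit, respectively a non-square unit. These covers are geometrically connected.

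\begin{lemma}\label{axioms}
The towers $(S_k^+)$ and $(S_k^-)$ satisfy \textup{(T1)--(T4)}.
\end{lemma}

\begin{proof}
We have $r_k/r_{k-1}=p^{b+1}$ for $k\geq2$, and $\V_p$ is lisse on $\cS[1/Np]$. This gives (T1) and (T2).

Let $\mathcal U\to\cS[1/Np]$ be a finite \'etale cover trivializing $\V_p/p$, and let $f:\mathcal U_k\to\mathcal U$ be the pullback of $\cS_k$. The monodromy group of $f$ is a $p$-group. Hence $f_*\mu_p$ is a successive extension of $r_k$ copies of $\mu_p$. The Kummer sequence gives
$$\dim_{\F_p}\Pic(\mathcal U_k)/p\leq\dim H^2(\mathcal U,f_*\mu_p)\leq r_k\dim H^2(\mathcal U,\mu_p).$$
The last group is finite, as $\mathcal U$ is of finite type over $\Z[1/p]$. Now $\Pic(\mathcal U_k)$ surjects onto the Picard group of the generic fiber of $\mathcal U_k$. The latter is finitely generated, and its rank is at least that of $\Pic(S_k)$. This proves (T3).

For any $\sigma$, the curve $S^\sigma(\C)$ maps to $\mathcal M(\C)$. It therefore carries a $\Z$-local system whose completion is $\V_p$, and whose monodromy group is Zariski dense in a special orthogonal group. By Salehi Golsefidy \cite{SG17}, the reductions modulo $p^k$ of a finitely generated group of integer matrices with semisimple Zariski closure form a family of expanders. By Brooks \cite{Bro86}, the corresponding Galois covers of $S^\sigma(\C)$ have a uniform spectral gap. So do their quotients, which proves (T4).
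\end{proof}

\subsection{Multiplicities}
The connection $\cV$ on $S$ is irreducible by (b). Hence there is an integer $m$ such that $\cV$ is generated, at every point of $S$, by the derivatives of $\omega$ of order less than $m$. In particular, each class $\lambda$ contributes to $Z(n)$ with multiplicities less than $m$. For $p$ large, the same derivatives generate $\cV$ on $\cS_p$. We also assume $p>m$.

\begin{lemma}\label{multiplicity}
Let $t$ be a local coordinate of $\cS_p$ at $P$, and let $e\in L_P$ have norm prime to $p$. Then $e$ does not lift to $\overline\F_p[t]/t^m$. Consequently, for $p\nmid n$, the number of points of $Z(n)$ reducing to $P$ is at most $m\,r(L_P,n)$, where $r(L_P,n)$ is the number of vectors of norm $n$ in $L_P$.
\end{lemma}

\begin{proof}
The de Rham realization of a lift is horizontal and orthogonal to $\omega$. Differentiating $(e.\omega)=0$, we find that $e$ is orthogonal at $P$ to the derivatives of $\omega$ of order less than $m$. Its realization at $P$ is then zero, so its norm is divisible by $p$. This proves the first assertion.

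Let $W=W(\overline\F_p)$. The quotient of $W[[t]]$ over which $e$ lifts is thus a $W$-module generated by fewer than $m$ elements. The generic fibers of these quotients make up the part of $Z(n)$ in the residue disc of $P$.
\end{proof}

\subsection{The ordinary discs}

\begin{proposition}\label{ordinary}
There is a finite set $T_p\subset\cS_p(\overline\F_p)$ with the following property. Let $s\in S(\C_p)$ reduce to a point outside $T_p$, and let $e$ be a special endomorphism of $\mathcal A_s$ of norm prime to $p$. Then the point of $S_k^\pm(\C_p)$ given by the line of $e$ is wild for every $k\geq2$.
\end{proposition}

\begin{proof}
The curve $\cS_p$ is generically ordinary. Otherwise a horizontal generator of $\cN$ would be orthogonal to $\omega$, and hence to all its derivatives, which is impossible.

Let $P$ be an ordinary point, and put
$$E=T_p\mathcal A_P(\overline\F_p),\qquad E'=T_p\mathcal A_P^\vee(\overline\F_p),\qquad F=\mathrm{Hom}(E',\Z_p(1)).$$
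The deformation of $\mathcal A_P$ over $W[[t]]$ is described by a Serre--Tate pairing $q:E\times E'\to1+(p,t)$; see \cite{Kat81}. An endomorphism $e$ lifts modulo an ideal if and only if all the units
$$u_{x,y}=q(ex,y)/q(x,e^\vee y)$$
are congruent to $1$ modulo this ideal.

We first define $T_p$. Take a connected finite \'etale cover of the ordinary locus on which the \'etale parts of $\mathcal A[p]$ and $\mathcal A^\vee[p]$ are constant. On this cover, the extension $\mathcal A[p]$ defines finitely many $\mu_p$-torsors. Their logarithmic differentials generate a finite group $\Theta$ of regular $1$-forms. At every point, these differentials have the expansions $d\log q(x,y)$ modulo $p$. In particular, $d\log u_{x,y}$ modulo $p$ is the expansion of an element of $\Theta$. Let $T_p$ consist of the non-ordinary points and of the images of the zeros of the nonzero elements of $\Theta$.

Now let $s$ and $e$ be as in the statement, and let $P\notin T_p$ be the reduction of $s$. If all the forms $d\log u_{x,y}$ were zero modulo $p$, then every $u_{x,y}$ would be congruent to $1$ modulo $(p,t^p)$. This contradicts Lemma \ref{multiplicity}. Hence for one of these units, say $u$, the form $d\log u$ is nonzero modulo $p$. It does not vanish at $P$, since $P\notin T_p$. So $u$ is an isomorphism from the residue disc $\Delta$ of $P$ onto $\{|u-1|<1\}$. Since $e$ lifts to $s$, we have $u(s)=1$.

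We compute the action on $e$ of the geometric fundamental group of $\Delta$ based at $s$. The module $T_p\mathcal A_s$ is an extension of $E$ by $F$, and $e$ preserves $F$. An element $\gamma$ acts on this module by $1+\kappa_\gamma$. Here $\kappa_\gamma\in\mathrm{Hom}(E,F)$ has as entries the Kummer characters of the $q(x,y)$, evaluated at $\gamma$. Therefore
$$\gamma e\gamma^{-1}-e=\kappa_\gamma e-e\kappa_\gamma\in\V_{p,s}\cap\mathrm{Hom}(E,F),$$
and the entries of this element are the Kummer characters of the $u_{x,y}$.

Any two elements of $\V_{p,s}\cap\mathrm{Hom}(E,F)$ have product zero in the Clifford algebra, so they are proportional. This intersection is therefore generated by one primitive isotropic vector $\nu$, and
$$\gamma e\gamma^{-1}=e+\chi(\gamma)\nu$$
for a character $\chi$ with values in $\Z_p$. The Kummer character of $u$ is a multiple of $\chi$. It is also surjective, so it equals $\chi$ up to a unit.

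The vectors $e$ and $\nu$ are independent modulo $p$, because $e$ has unit norm. Hence $\gamma$ fixes the line of $e$ modulo $p^k$ if and only if $p^k$ divides $\chi(\gamma)$. The component $\Omega$ of Definition \ref{wild} is thus the cover $w^{p^k}=u$. It is the disc $\{|w-1|<1\}$, we may place our point at $w=1$, and the map to level $k-1$ is $w\mapsto w^p$.
\end{proof}

\subsection{The remaining discs}
We now show that few Hodge points reduce to $T_p$. The first step is an argument in the style of Stepanov.

\begin{lemma}\label{superspecial}
The number of superspecial points of $\cS_p$ is $o(p)$ as $p\to\infty$.
\end{lemma}

\begin{proof}
Fix $j\geq1$. Let $\mathcal H$ be the bundle on $S$ of homogeneous functions of degree $j$ on the isotropic cone of $\cV$. Its rank is $R\asymp j^b$. Its connection is irreducible by (b), since harmonic polynomials form an irreducible representation of $\mathrm{SO}(V)$.

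Let $\nabla$ denote the derivative along a fixed nonzero rational vector field. For a rational section $G$ of $\mathcal H$, consider the $R-1$ conditions
$$(\nabla^iG)(\omega)=0,\qquad0\leq i\leq R-2.$$
By the Leibniz rule, they are equivalent to the vanishing on $G$ of the linear form ``evaluation at $\omega$'' and of its first $R-2$ derivatives. These are linear equations over $K(S)$, so there is a solution $G\neq0$. By irreducibility, $G,\nabla G,\dots,\nabla^{R-1}G$ form a basis of $\mathcal H$ on a dense open set $U$. We take $U$ so small that the vector field has no zero or pole there. For $p$ large, all of this reduces modulo $p$.

On $\cS_p$, the restriction of $G$ to $\cN$ is a rational section of $\cN^{-j}\simeq\omega^{pj}$. It is regular on $U$ and has $O_j(1)$ poles, counted with multiplicity. If $\nu$ is a horizontal local generator of $\cN$, the $i$-th derivative of $G(\nu)$ is $(\nabla^iG)(\nu)$. These derivatives do not all vanish, so the section is nonzero. At a superspecial point of $U$ they vanish for $i\leq R-2$. For $p>R$, the section therefore has a zero of order at least $R-1$ at such a point.

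The number of superspecial points is thus at most
$$\frac{pj\deg\omega}{R-1}+O_j(1).$$
Since $j/R\to0$ as $j\to\infty$, the lemma follows.
\end{proof}

\begin{proposition}\label{mass}
There are numbers $\eta_p$, tending to $0$ as $p\to\infty$, with the following property. If $n$ is prime to $p$ and large enough in terms of $p$, then at most $\eta_pn^{b/2}$ points of $Z(n)$ reduce to $T_p$.
\end{proposition}

\begin{proof}
By Lemma \ref{multiplicity}, it is enough to bound $\sum_{P\in T_p}r(L_P,n)$. The lattices of rank at most $b+1$ contribute $O_{p,\epsilon}(n^{(b-1)/2+\epsilon})$.

Suppose that $L_P$ has rank $b+2\geq5$. The classical asymptotic formula \cite[Chapter 11]{Iwa97} reads
$$r(L_P,n)=\frac{c_b\,n^{b/2}}{\sqrt{\det L_P}}\prod_\ell\mu_\ell(n,L_P)+o(n^{b/2}),$$
where the $\mu_\ell$ are the local densities and $c_b$ depends only on $b$. For $\ell\neq p$ the densities are those of $(V,-Q)$, and their product is bounded independently of $n$ and $p$. As $p\nmid n$, all solutions modulo $p$ are nonsingular. There are at most $2p^{b+1}$ of them, so $\mu_p\leq2$.

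The point $P$ is not ordinary, so $\omega_P+\cN_P$ is totally isotropic. The de Rham realization of $L_P$ is orthogonal to this space. Hence the Gram matrix of $L_P$ modulo $p$ has rank at most $b+2-2\dim(\omega_P+\cN_P)$. It follows that $p^2$ divides $\det L_P$, and that $p^4$ divides it unless $P$ is superspecial.

The non-ordinary points are the zeros of the pairing between $\omega$ and $\cN$, which is a nonzero section of $\omega^{p-1}$. There are therefore $O(p)$ of them. By Lemma \ref{superspecial},
$$\limsup_{n\to\infty,\ p\nmid n}\ n^{-b/2}\sum_{P\in T_p}r(L_P,n)\ll\frac{o(p)}p+\frac{O(p)}{p^2},$$
with a constant independent of $p$.
\end{proof}

\section{End of the proof and applications}

\subsection{The average height}
We use one estimate from the work of Shankar, Shankar, Tang and Tayou \cite[\S\S3 and 5]{SSTT22}, extended to bad reduction by Tayou \cite[\S4]{Tay25}. It combines the modularity theorem of Howard and Madapusi Pera \cite{HM20} with the asymptotics of the automorphic Green functions.

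\begin{theorem}[\cite{SSTT22,Tay25}]\label{SSTT}
Let $t\in\mathcal M(K)$ lie on no divisor $\mathcal Z(n)$. Let $i(t,n)$ be the finite part of the arithmetic intersection number of the closures of $t$ and $\mathcal Z(n)$ in a toroidal compactification of $\mathcal M$. Then, as $n\to\infty$,
$$i(t,n)+\sum_{\sigma:K\to\C}\ \sum_\lambda\log^+\frac n{Q(\lambda^+)}\ll n^{b/2}\log n.$$
Here $\lambda$ runs over the vectors of norm $n$ in the lattice attached to $\sigma(t)$, and $\lambda^+$ is the sum of the components of $\lambda$ of types $(2,0)$ and $(0,2)$.
\end{theorem}

\begin{corollary}\label{height}
We have $\sum_{s\in Z(n)}h(s)\ll n^{b/2}\log n$, the sum being over geometric points.
\end{corollary}

\begin{proof}
The curve $S$ has an algebraic point $t$ outside the Hodge locus \cite{And96}. We may enlarge $K$ so that $t$ is rational. Let $h_t$ be a non-negative Weil height for the divisor $t$. Since $h\ll h_t+1$ and $\deg Z(n)\ll n^{b/2}$, it is enough to bound $\sum h_t(s)$.

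Choose a regular model of $S$ which maps to the coarse space of the toroidal compactification, and use it to define the finite part of $h_t$. On this model, the pullback of the closure of $\mathcal Z(n)$ is the sum of the closure of $Z(n)$ and of an effective vertical divisor. So the finite places contribute $O(i(t,n))$.

At an embedding $\sigma$, take $\log^+(\rho/|z(s)|)$ as the local height, where $z$ is a coordinate centered at $\sigma(t)$ and $\rho$ is small. Let $\lambda$ be a Hodge class of norm $n$ at a point $s$ with $|z(s)|<\rho$, transported to $\sigma(t)$. Its coordinates are $O(\sqrt n)$, so $Q(\lambda^+)\ll n|z(s)|^2$. For $\rho$ small enough, this gives
$$\log\frac\rho{|z(s)|}\leq\log^+\frac n{Q(\lambda^+)}.$$
By compactness of the unit sphere of $V_\R$, the functions $(\lambda.\omega)$ have a bounded number of zeros in the disc $|z|<\rho$. We conclude by Theorem \ref{SSTT}.
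\end{proof}

\subsection{Points with two classes}
The following is a standard use of the Pila--Wilkie theorem.

\begin{lemma}\label{two}
The number of points of $S(\C)$ carrying two independent Hodge classes of norm at most $X$ is $O_\epsilon(X^\epsilon)$ for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Cover $S(\C)$ by finitely many closed discs, and trivialize $\V_\Z$ on each of them. The classes in question have coordinates $O(\sqrt X)$. Over one disc, consider the triples $(\lambda,\lambda',s)$ where $\lambda,\lambda'\in V_\R$ are independent and orthogonal to $\omega(s)$. They form a set definable in $\R_{\mathrm{an}}$.

Suppose that the bound fails. By the semi-rational counting theorem \cite[Corollary 7.2]{HP16}, this set contains a path along which $(\lambda,\lambda')$ is semi-algebraic and $s$ is not constant. The period quadric has dimension $b\geq3$, and each pair $(\lambda,\lambda')$ cuts out a subvariety of codimension $2$ in it. Along the path, $\omega(s)$ therefore stays in an algebraic subvariety of dimension at most $b-1$. By analytic continuation, this subvariety contains the image of the universal cover of $S(\C)$. This contradicts (b).
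\end{proof}

\subsection{An upper bound}\label{end}
We return to the setting of the introduction.

\begin{theorem}\label{upper}
Let $\eta>0$. For every prime $p$ which is large enough in terms of $\V_\Z$ and $\eta$, there is a constant $C$ with the following property. Let $X\geq C$, let $d\geq1$, and let $I\subset[X,2X]$ be a set of integers prime to $p$. Then the number of points of $\sum_{n\in I}Z(n)$ of degree at most $d$ is at most
$$\eta\,|I|\,X^{b/2}+Cd^4(\log dX)^{16}.$$
\end{theorem}

\begin{proof}
The statement is implied by the same statement for a finite extension of $K$, for a finite cover of $S$, or for a lattice containing $\V_\Z$ with finite index. Indeed, these changes multiply degrees by a bounded factor and can only increase the number of points. By (a), we may therefore assume that we are in the situation of Section \ref{KS}.

Take $p$ so large that the results of Section 3 apply and that $\eta_p(2X)^{b/2}\leq\frac\eta4X^{b/2}$. We view the points of $\sum_{n\in I}Z(n)$ as pairs $(s,\lambda)$ counted with multiplicity. We discard four kinds of pairs.

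\begin{enumerate}
\item The pairs for which $s$ carries two independent classes of norm at most $2X$. The Hodge classes at one point form a definite lattice of rank at most $b$. Those of norm $n\leq2X$ have coordinates $O(\sqrt X)$ and lie on a quadric, so their number is $O(X^{(b-1)/2})$, uniformly in $s$. By Lemma \ref{two}, we discard $o(|I|X^{b/2})$ pairs.
\item The pairs for which $\lambda$ is divisible by an integer $a>\log X$. For each $n$ there are $\ll\sum_{a>\log X}(n/a^2)^{b/2}=o(X^{b/2})$ of them.
\item The pairs with $h(s)>(\log X)^2$. By Corollary \ref{height}, there are $o(|I|X^{b/2})$ of them.
\item The pairs for which more than half of the conjugates of $s$ over $K$ reduce to $T_p$. The divisor $Z(n)$ is defined over $K$, so by Proposition \ref{mass} there are at most $\frac\eta2|I|X^{b/2}$ of them.
\end{enumerate}
For $X$ large, we have discarded at most $\eta|I|X^{b/2}$ pairs.

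Let $(s,\lambda)$ be a remaining pair with $\deg s\leq d$, and view $\lambda$ as a special endomorphism of $\mathcal A_s$. Its conjugates over $K(s)$ have the same norm, so by (1) they are equal to $\pm\lambda$. The line of $\lambda$ therefore defines a compatible system of $K(s)$-points in one of the two towers $(S_k^\pm)$. By (3), (4) and Proposition \ref{ordinary}, the closed point $s$ belongs to the set $\mathcal E(d,(\log X)^2)$ of that tower.

By Lemma \ref{axioms} and Theorem \ref{tower}, there are $O(d^3(\log dX)^{15})$ such closed points. Each of them has at most $d$ geometric points. By (1) and (2), each geometric point carries at most $2\log X$ remaining classes, and each class has multiplicity less than $m$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\epsilon<b/8$. For (ii), apply Theorem \ref{upper} with $X=n$, $I=\{n\}$ and $d=n^{b/8-\epsilon}$. The second term is $o(n^{b/2})$, and we conclude by \eqref{count}.

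For (i), fix $\eta>0$ and a prime $p>1/\eta$ as in Theorem \ref{upper}. The integers $n\leq X$ which are divisible by $p$ or smaller than $\eta X$ contribute $O(\eta X^{(b+2)/2})$ points. Divide the other integers among the intervals $[2^{-j}X,2^{1-j}X]$, $j\geq1$, and apply Theorem \ref{upper} to each interval with $d=X^{(b+2)/8-\epsilon}$. The total number of points of degree at most $d$ is
$$O\big(\eta X^{(b+2)/2}\big)+O_\eta\big(X^{(b+2)/2-4\epsilon}(\log X)^{16}\big).$$
The first constant does not depend on $\eta$, and $\eta$ is arbitrary.
\end{proof}

\subsection{Families of K3 surfaces}

\begin{proof}[Proof of Corollary \ref{quartic}]
The local monodromies of a Lefschetz pencil of surfaces have order $2$. After a ramified cover $S\to\mathbb P^1$, the primitive cohomology thus extends to a variation of Hodge structure on the projective curve $S$, with $b=19$. Its monodromy group has finite index in the orthogonal group of the lattice \cite{Bea86}, so Theorem \ref{main}(i) applies.

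It remains to see that the number of distinct points in $\sum_{n\leq X}Z(n)$ has order $X^{21/2}$. By \eqref{count}, Lemma \ref{two} and the estimates in (1) and (2) above, there is a fixed $a_0$ for which $\gg X^{21/2}$ pairs $(s,\lambda)$ have the following two properties. The class $\lambda$ is divisible by no integer larger than $a_0$, and every class of norm at most $X$ at $s$ is proportional to $\lambda$. Each $s$ occurs in a bounded number of these pairs, multiplicities included.
\end{proof}

\begin{proof}[Proof of Corollary \ref{elliptic}]
Write $(H.H)=2\delta$. The class $jH+\lambda$ has square zero if and only if $\lambda$ has norm $\delta j^2$. A projective K3 surface with a nonzero divisor class of square zero is elliptic. The lattice $H^\perp$ contains a hyperbolic plane, so $\delta j^2\in A$ and $\deg Z(\delta j^2)\asymp j^{19}$. By the estimate in (1) above and the bound on multiplicities, the number of distinct points has the same order. For any fixed prime $p\nmid\delta$, the integer $\delta j^2$ is prime to $p$ for all primes $j\neq p$. We conclude by Theorem \ref{main}(ii), letting $\eta$ tend to $0$.
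\end{proof}

\end{document}
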